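\documentclass[a4paper]{article}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,comma,authoryear]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\hJ}{\hat J}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{On the Number of Knots of the Log-Concave\\ Maximum Likelihood Estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The maximum likelihood estimator of a log-concave density on the real line has a piecewise linear logarithm. We prove that, for every log-concave density and sample size $n$, the number of pieces is at most a universal multiple of $n^{1/5}$, except on an event of probability $\exp(-n^{1/5})$. This answers a question of Polyanskiy and Wu. The order is attained whenever the true log-density is smooth and strictly curved on some interval. If the true log-density consists of $m$ affine pieces, the bound improves to $m\log n$. The proof uses the optimality conditions to recast the estimator as the solution of a problem that is linear in the spacings of the sample, and then reads off the number of pieces from the Jacobian of a change of variables. As a consequence, we show that the limit process of the estimator, the invelope of integrated Brownian motion, has isolated knots.
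\end{abstract}

\section{Introduction}

The log-concave maximum likelihood estimator (MLE) is one of the basic tools of shape-constrained inference. \citet{DR09} show that its logarithm is piecewise linear with knots at observations, and characterize it by first-order conditions. \citet{BRW09} derive its pointwise limit distribution. \citet{DW16} and \citet{KS16} establish the rate $n^{-4/5}$ in squared Hellinger distance, and \citet{KGS18} show that the rate is nearly parametric if the true log-density has few affine pieces. None of these results limits the number of knots. In particular, \citet{BRW09} bound the distance between neighbouring knots from above, which does not prevent knots from clustering. We know of no earlier upper bound on the number of pieces of smaller order than $n$.

More is known for related estimators. The number of pieces of the Grenander estimator is studied in \citet{GL93} and \citet{G11}. In convex regression with Gaussian errors, the number of knots is a divergence and can be handled by Stein's identity \citep{MW00}. \citet{PW20} show that the nonparametric MLE of a subgaussian normal mixture has $O(\log n)$ atoms, and call this self-regularization. Multivariate versions over a fixed compact parameter set are due to \citet{HSW26} and, for a randomly reweighted likelihood, to \citet{J26}. Among the open problems in Section~5.6 of \citet{PW20} is the typical number of pieces of the log-concave MLE, for which $O(n^{1/5})$ is the expected answer.

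In this paper, we confirm this answer. The number $K$ of pieces satisfies
$$
P\big(K>C(n^{1/5}+t)\big)\le e^{-t}\qquad(t\ge0)
$$
with one constant $C$ for all log-concave densities and all $n$. We also give a matching lower bound and an adaptive upper bound. Finally, we show that the knots of the limit process constructed by \citet{GJW01} are isolated. This was left open there, and we know of no earlier proof.

Our approach follows the treatment of the Lasso by \citet{ES20}. They use the optimality conditions to describe exactly which data lead to a given solution, and obtain its finite-sample law by a substitution whose Jacobian is the Gram determinant of the active regressors. Here the active regressors are the hat functions at the knots. To turn such a determinant into a bound on the size of the model, we use an injective multiplicative map of the kind that \citet{J26} applies to artificial random weights. The log-concave likelihood has no such weights, and its constraints move with the data. What makes the argument possible is that, on the quantile scale, the spacings of the sample play the role of weights exactly (Theorem~\ref{thm:equiv}), and that their law is dominated by a product of exponential laws (Theorem~\ref{thm:dom}).

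Section~\ref{sec:setting} fixes notation and records the optimality conditions. Section~\ref{sec:spacings} describes the estimator through the spacings. The number of knots is treated in Section~\ref{sec:knots}, and Section~\ref{sec:conclusion} concludes.

\section{Setting, Notation, and Basic Results}
\label{sec:setting}

Let $x_1<\dots<x_n$, $n\ge2$, be the ordered values of an i.i.d.\ sample from a log-concave density $f_0$, and let $F_n$ be the empirical distribution function. Log-concave densities are taken to be upper semicontinuous. The MLE $\hat f$ maximizes $\sum_i\log f(x_i)$ over all log-concave densities, and $\hat F$ is its distribution function. We put
$$
N=n-1,\qquad \delta_l=x_{l+1}-x_l,\qquad u_l=l/n\qquad(l=1,\dots,N),
$$
and $\rho(t)=t-1-\log t\ge0$ for $t>0$. Integrals without limits are over $[0,1]$. The letters $c$ and $C$ denote positive universal constants that may change from line to line.

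The optimality conditions are taken from \citet[Theorems~2.1 and 2.4, Corollary~2.5]{DR09}.

\begin{lemma}\label{lem:kkt}
The MLE exists, is unique, and vanishes outside $[x_1,x_n]$. There are observations $x_1=\tau_0<\tau_1<\dots<\tau_K=x_n$ such that $\log\hat f$ is affine on each $[\tau_{j-1},\tau_j]$, with strictly decreasing slopes. The function $D(t)=\int_{x_1}^t(\hat F-F_n)$ satisfies $D\le0$ on $[x_1,x_n]$, and
$$
D(\tau_j)=0,\qquad F_n(\tau_j)-1/n\le\hat F(\tau_j)\le F_n(\tau_j)\qquad(j=0,\dots,K).
$$
\end{lemma}

We call the $\tau_j$ the \emph{knots}. Our object of study is $K$, the number of pieces.

Let $\J$ be the set of continuous concave functions on $[0,1]$ that are positive on $(0,1)$. For a log-concave density $f$ with distribution function $F$, the density-quantile function $J_f=f\circ F^{-1}$ \citep{P79} has derivative $(\log f)'\circ F^{-1}$ almost everywhere and extends to an element of $\J$ \citep{B96}. We write $J_0=J_{f_0}$ and $\hJ=J_{\hat f}$, and set
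$$
v_j=\hat F(\tau_j),\qquad A_j=[v_{j-1},v_j],\qquad L_j=\{l:\tau_{j-1}\le x_l<\tau_j\}.
$$
The function $\hJ$ is positive on $[0,1]$ and affine on each \emph{cell} $A_j$, with strictly decreasing slopes. By Lemma~\ref{lem:kkt}, we have $u_l\in A_j$ for $l\in L_j$, and
\begin{equation}\label{eq:cells}
1/n\le v_j\le1-1/n,\qquad v_{j+1}-v_{j-1}\ge1/n\qquad(1\le j\le K-1).
\end{equation}
On the quantile scale, the optimality conditions take the following form.

\begin{corollary}\label{cor:kkt}
For $j=1,\dots,K$ and every continuous concave function $\eta$ on $A_j$,
$$
\sum_{l\in L_j}\delta_l\,\eta(u_l)\ \ge\ \int_{A_j}\eta/\hJ,
$$
with equality if $\eta$ is affine.
\end{corollary}

\begin{proof}
By uniform approximation, we may take $\eta$ piecewise linear. Let $c_l$ be the slope of a supporting line at $u_l$, so that $c_l$ is non-increasing in $l$. On $[x_l,x_{l+1})$ we have $F_n=u_l$, and therefore $\eta(\hat F)\le\eta(u_l)+c_l(\hat F-F_n)$. Integrate over $[\tau_{j-1},\tau_j]$, substitute $u=\hat F(x)$, and sum by parts. As $D$ vanishes at both ends,
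$$
\int_{A_j}\eta/\hJ-\sum_{l\in L_j}\delta_l\eta(u_l)
\le\sum_{l\in L_j}c_l\big(D(x_{l+1})-D(x_l)\big)
=\sum_{l:\ l-1,\,l\in L_j}(c_{l-1}-c_l)D(x_l)\le0.
$$
For affine $\eta$, apply this to $\eta$ and to $-\eta$.
\end{proof}

We also need to compare sums with integrals.

\begin{lemma}\label{lem:riemann}
Every $J\in\J$ satisfies $0\le\sum_{l=1}^N\log J(u_l)-N\int\log J\le3\log(en)$.
\end{lemma}

\begin{proof}
The $\mathrm{Beta}(l,n-l)$ law has mean $u_l$, and the densities of these $N$ laws add up to the constant $N$. Jensen's inequality for the concave function $\log J$ gives the lower bound.

For the upper bound, scale $J$ so that $\max J=1$. Then $J(u)\ge\min(u,1-u)$. Put $u_0=0$ and $u_n=1$, and let the maximum be attained in $[u_a,u_{a+1}]$. Bound $\log J(u_l)$ by $n\int_{u_l}^{u_{l+1}}\log J$ for $l<a$, by $n\int_{u_{l-1}}^{u_l}\log J$ for $l>a+1$, and by $0$ otherwise. At most three intervals of the grid remain unused, and on each of them $n$ times the integral of $\log J$ is at least $n\int_0^{1/n}\log u\,du=-\log(en)$. The sum is thus at most $n\int\log J+3\log(en)$, and $n\int\log J\le N\int\log J$.
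\end{proof}

\section{The Estimator as a Function of the Spacings}
\label{sec:spacings}

\subsection{An Equivalent Optimization Problem}

For $J\in\J$, define
$$
\ell(J)=\int\log J-\sum_{l=1}^N\delta_lJ(u_l)+1.
$$
The data enter $\ell$ linearly, and the set $\J$ does not depend on them. The next result, which holds for any $x_1<\dots<x_n$, shows that maximizing $\ell$ yields the MLE.

\begin{theorem}\label{thm:equiv}
\begin{enumerate}
\item[(a)] The function $\hJ$ is the unique maximizer of $\ell$ over $\J$. More precisely, for $J\in\J$ and $y=J/\hJ$,
$$
\ell(\hJ)-\ell(J)=\sum_{j=1}^K\Big(\int_{A_j}\rho(y)+\Gamma_j\Big),
\qquad
\Gamma_j=\sum_{l\in L_j}\delta_lJ(u_l)-\int_{A_j}y\ \ge0.
$$
\item[(b)] Every log-concave density $f$ satisfies $\frac1n\sum_i\log f(x_i)\le\ell(J_f)$, with equality for $f=\hat f$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Corollary~\ref{cor:kkt} gives $\Gamma_j\ge0$ and $\sum_l\delta_l\hJ(u_l)=1$. Hence $\ell(\hJ)=\int\log\hJ$ and
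$$
\ell(\hJ)-\ell(J)=-\int\log y+\sum_l\delta_lJ(u_l)-1,
$$
which is the stated expression. It vanishes only if $y\equiv1$.

(b) We may assume $f(x_i)>0$ for all $i$. Let $\psi=\log f$, and let $(a,b)$ be the interior of the support of $f$. Since $\psi$ is unimodal and integrable with respect to $F$ and $F_n$, Fubini's theorem gives
\begin{equation}\label{eq:parts}
\int_a^b\psi'\,(F_n-F)=\int_a^b\psi f-\frac1n\sum_i\psi(x_i)=\int\log J_f-\frac1n\sum_i\psi(x_i).
\end{equation}
The tangent of $J_f$ at $F(x)$ shows that, for almost all $x\in(a,b)$,
$$
0\le J_f(F_n(x))\le f(x)+\psi'(x)\big(F_n(x)-F(x)\big).
$$
The integral of the middle term over $[x_1,x_n]$ is $\sum_l\delta_lJ_f(u_l)$. This sum is therefore at most one plus the quantity in \eqref{eq:parts}, which is the asserted inequality. For $f=\hat f$, the left-hand side of \eqref{eq:parts} is zero, because $\psi'$ is constant between knots and $D$ vanishes at the knots. So $\frac1n\sum_i\psi(x_i)=\int\log\hJ=\ell(\hJ)$.
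\end{proof}

From now on, $y$ and $\Gamma_j$ refer to $J=J_0$. We define
\begin{equation}\label{eq:Delta}
\Delta=N\big(\ell(\hJ)-\ell(J_0)\big)=\sum_{j=1}^K\Delta_j,
\qquad
\Delta_j=N\Big(\int_{A_j}\rho(y)+\Gamma_j\Big)\ge0.
\end{equation}
By part (b), $\Delta$ is at most the log-likelihood ratio $\Lambda=\sum_i\log\big(\hat f(x_i)/f_0(x_i)\big)$.

\subsection{The Distribution of the Spacings}

Let $Q$ be the law under which the normalized spacings
$$
\xi_l=N\,J_0(u_l)\,\delta_l\qquad(l=1,\dots,N)
$$
are independent standard exponential variables. That spacings are approximately exponential is classical. Under log-concavity, one direction of this approximation holds pointwise.

\begin{theorem}\label{thm:dom}
The law of $(\delta_1,\dots,\delta_N)$ has a density with respect to $Q$ that is bounded by $(en)^{3/2}$.
\end{theorem}

\begin{proof}
With $d_i=\delta_1+\dots+\delta_{i-1}$, the Lebesgue density of the spacings is
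$$
p(\delta)=n!\int_{-\infty}^\infty\prod_{i=1}^nf_0(x+d_i)\,dx.
$$
Write the product as its power $N/n$ times its power $1/n$. The first factor is at most $e^{N\ell(J_0)}$ by Theorem~\ref{thm:equiv}(b), and this bound does not depend on $x$. The second factor is at most $\frac1n\sum_if_0(x+d_i)$, which integrates to one. Using Lemma~\ref{lem:riemann}, we get
$$
p(\delta)\le n!\,e^{N\ell(J_0)}\le n!\,(e/N)^N\prod_{l=1}^NNJ_0(u_l)\,e^{-\xi_l}.
$$
The last product is the density of $Q$, and $n!\,(e/N)^N\le en\sqrt N$ by Stirling's formula.
\end{proof}

\section{The Number of Knots}
\label{sec:knots}

Every $\xi\in(0,\infty)^N$ determines a sample up to translation. We may therefore regard $K$, $\hJ$, $\Delta$ and
$$
r_l=\hJ(u_l)/J_0(u_l)\qquad(l=1,\dots,N)
$$
as functions of $\xi$, and study them under $Q$.

\subsection{Knots and the Likelihood Ratio}

\begin{theorem}\label{thm:moment}
For every log-concave $f_0$ and every $n\ge2$,
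$$
\E\exp\big(K/60-3\Delta\big)\le(en)^5.
$$
\end{theorem}

\begin{proof}
\emph{Step 1: the change of variables.} The function
$$
\Psi(\xi)=\max_{J\in\J}\Big\{N\int\log J-\sum_l\xi_l\frac{J(u_l)}{J_0(u_l)}\Big\}
$$
is finite and convex on $(0,\infty)^N$. By Theorem~\ref{thm:equiv}(a), the maximum is attained at $\hJ$, so $-r(\xi)$ is a subgradient at $\xi$. In particular,
\begin{equation}\label{eq:mono}
\sum_l(\xi_l-\tilde\xi_l)\big(r_l(\xi)-r_l(\tilde\xi)\big)\le0\qquad\text{for all }\xi,\tilde\xi.
\end{equation}
By Alexandrov's theorem \citep[Theorem~14.25]{V09}, at almost every $\xi$ the function $\Psi$ has a second-order Taylor expansion with Hessian $\nabla^2\Psi\succeq0$, and $-r$ is differentiable with the same matrix as its derivative.

Define $T:(0,\infty)^N\to(0,\infty)^N$ by
$$
T_l(\xi)=\frac{2\xi_l}{1+r_l(\xi)}.
$$
If $T(\xi)=T(\tilde\xi)$, then $\xi_l-\tilde\xi_l$ and $r_l(\xi)-r_l(\tilde\xi)$ have the same sign for each $l$, and \eqref{eq:mono} forces $\xi=\tilde\xi$. So $T$ is injective. Its Jacobian determinant is
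$$
\det(I+\Omega\nabla^2\Psi)\prod_l\frac2{1+r_l},\qquad\Omega=\diag\Big(\frac{\xi_l}{1+r_l}\Big).
$$
We apply the area formula on the set where $T$ is differentiable \citep[3.1.8 and 3.2.5]{F69} to the probability density $\exp(-\sum_l\xi_l)$. This gives
\begin{equation}\label{eq:area}
\E_Q\big[e^{-Z}\det(I+\Omega\nabla^2\Psi)\big]\le1,
\qquad
Z=\sum_l\Big(\log\frac{1+r_l}2+\xi_l\frac{1-r_l}{1+r_l}\Big).
\end{equation}

\emph{Step 2: an upper bound on $Z$.} Lemma~\ref{lem:riemann}, applied to $(\hJ+J_0)/2$ and to $J_0$, yields
$$
\sum_l\log\frac{1+r_l}2\le N\int\log\frac{1+y}{2y}+3\log(en).
$$
The harmonic mean $\bar J=2J_0\hJ/(J_0+\hJ)$ is concave. By Corollary~\ref{cor:kkt},
$$
\sum_l\xi_l\frac{1-r_l}{1+r_l}=N\sum_l\delta_l\big(J_0(u_l)-\bar J(u_l)\big)
\le N\sum_j\Gamma_j+N\int\Big(y-\frac{2y}{1+y}\Big).
$$
The two integrands add up to $\rho(y)+\rho\big(2/(1+y)\big)$. The function $\rho(t)-\rho\big(2/(1+t)\big)$ vanishes at $t=1$ and has derivative $(t-1)\big(t^{-1}-(1+t)^{-2}\big)$, so it is non-negative. With \eqref{eq:Delta}, we conclude that
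\begin{equation}\label{eq:Z}
Z\le2\Delta+3\log(en).
\end{equation}

\emph{Step 3: a lower bound on the Hessian.} Let $\eta$ be continuous on $[0,1]$ and affine on each cell, and put $h=\eta/\hJ$. As $\hJ$ is positive and its slopes decrease strictly, $\hJ+\eps\eta\in\J$ for all small $\eps$ of either sign. We use this function as a competitor in $\Psi(\xi+\eps z)$, where $z\in\mathbb R^N$. Corollary~\ref{cor:kkt} gives $\sum_l\xi_lr_lh(u_l)=N\int h$, so that
$$
\Psi(\xi+\eps z)\ge\Psi(\xi)-\eps\sum_lz_lr_l-\eps^2\Big(\sum_lz_lr_lh(u_l)+\frac N2\int h^2\Big)+O(\eps^3).
$$
At a point where the Taylor expansion exists, it follows that
\begin{equation}\label{eq:hess}
z'\nabla^2\Psi\,z\ge-2\sum_lz_lr_lh(u_l)-N\int h^2.
\end{equation}
For odd $j$ with $1\le j\le K-1$, let $\eta_j$ be the hat function that equals $\hJ$ at $v_j$ and vanishes at all other $v_i$. Put $h_j=\eta_j/\hJ$ and
$$
b_j=\Big(N\int h_j^2\Big)^{-1/2}\big(r_lh_j(u_l)\big)_{l=1}^N.
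$$
The sets $\{h_j\ne0\}$ are disjoint. Maximizing \eqref{eq:hess} over linear combinations of the $\eta_j$ therefore gives $\nabla^2\Psi\succeq\sum_jb_jb_j'$. The vectors $b_j$ have disjoint supports as well, and hence
\begin{equation}\label{eq:gram}
\det(I+\Omega\nabla^2\Psi)\ge\prod_{j\text{ odd}}\big(1+b_j'\Omega b_j\big),
\qquad
b_j'\Omega b_j=\frac1{\int h_j^2}\sum_l\frac{\delta_l\,\eta_j(u_l)^2}{\hJ(u_l)+J_0(u_l)}.
\end{equation}

\emph{Step 4: most knots contribute a constant factor.} Call such an odd index $j$ \emph{good} if
$$
\Delta_j+\Delta_{j+1}\le1\qquad\text{and}\qquad\max\{\hJ(v_{j-1}),\hJ(v_{j+1})\}\le2\hJ(v_j).
$$
Let $j$ be good, and write $A=A_j\cup A_{j+1}$, $L=L_j\cup L_{j+1}$, and $|A|$ for the length of $A$. We have $0\le h_j\le1$, and $h_j$ is at least half of the hat function of height one on $A$. Thus $\int h_j^2\le\int h_j$ and $\int h_j\ge|A|/4$. Corollary~\ref{cor:kkt} gives $\sum_{l\in L}\delta_l\eta_j(u_l)=\int h_j$. Together with $t\le2+2\rho(t)$ and with $|A|\ge1/n$ from \eqref{eq:cells}, it also gives
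$$
\sum_{l\in L}\delta_l\big(\hJ(u_l)+J_0(u_l)\big)=|A|+\int_Ay+\Gamma_j+\Gamma_{j+1}\le3|A|+\frac2N\le7|A|.
$$
By the Cauchy--Schwarz inequality,
$$
b_j'\Omega b_j\ge\frac{(\int h_j)^2}{7|A|\int h_j^2}\ge\frac1{28}.
$$

It remains to count the good indices among the $\lfloor K/2\rfloor$ odd ones. At most $\Delta$ of them violate the first condition. On $[1/n,1-1/n]$, concavity gives $\hJ\ge\max\hJ/n$, so the total variation of $\log\hJ$ there is at most $2\log n$. By \eqref{eq:cells}, this interval contains all cells but the first and the last. Hence at most $2\log_2n+2$ indices violate the second condition. It follows from \eqref{eq:gram} that
$$
\log\det(I+\Omega\nabla^2\Psi)\ge\Big(\frac K2-\Delta-2\log_2n-\frac52\Big)\log\frac{29}{28}\ge\frac K{60}-\Delta-\frac12\log(en).
$$
With \eqref{eq:area} and \eqref{eq:Z}, we obtain $\E_Q\exp(K/60-3\Delta)\le(en)^{7/2}$. Theorem~\ref{thm:dom} completes the proof.
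\end{proof}

Since $\Delta\le\Lambda$, the inequalities of Markov and Jensen yield the following statement in terms of the original likelihood. Note that $\Lambda/n$ is the loss studied in \citet{KGS18}.

\begin{corollary}
For all $t\ge0$, we have $K\le180\Lambda+300\log(en)+60t$ with probability at least $1-e^{-t}$. Moreover, $\E K\le180\,\E\Lambda+300\log(en)$.
\end{corollary}

\subsection{Self-Regularization and Adaptation}

We now bound $\Delta$. Put $a_n=n^{1/5}$. If $\log f_0$ consists of at most $m$ affine pieces on its support, we may instead take $a_n=m\log(en)$. The proof relies on standard tools.

\begin{proposition}\label{prop:Delta}
With either choice of $a_n$, we have $P\big(\Delta>C(a_n+t)\big)\le e^{-t}$ for all $t\ge0$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:riemann}, applied to $\hJ$ and $J_0$, shows that
$$
\Delta\le3\log(en)+S,\qquad S=\sum_{l=1}^N\big(\log r_l-\xi_l(r_l-1)\big).
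$$
As $\log(en)\le Ca_n$, by Theorem~\ref{thm:dom} and Markov's inequality it suffices to prove $\E_Qe^{cS}\le e^{Ca_n}$. We work under $Q$. For the mean $\bar\xi$ of $s$ of the variables $\xi_l$, Chernoff's bound reads
\begin{equation}\label{eq:chernoff}
Q\big(s\rho(\bar\xi)>t\big)\le2e^{-t},\qquad\text{so that}\qquad\E_Qe^{s\rho(\bar\xi)/2}\le3.
\end{equation}

\emph{The general case.} Split the indices $l\le n/2$ into the blocks $B=\{l\le n/2:a\le l<2a\}$, $a=1,2,4,\dots$, and split the remaining indices likewise in terms of $n-l$. Let
$$
S_B=\sup_{J\in\J}\sum_{l\in B}\big(\log q_l-\xi_l(q_l-1)\big),\qquad q_l=J(u_l)/J_0(u_l).
$$
We claim that a block of size $s$ satisfies
\begin{equation}\label{eq:block}
Q\big(S_B>C(s^{1/5}+t)\big)\le4e^{-t}\qquad(t\ge0).
\end{equation}
This implies $\E_Qe^{cS_B}\le\exp(Cs^{1/5})$. The $S_B$ are independent, $S\le\sum_BS_B$, and $\sum_B|B|^{1/5}\le Cn^{1/5}$, so the claim suffices.

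By symmetry, consider a block in the left half. For $J\in\J$ and $0<u\le u'\le\min(2u,1/2)$, concavity and positivity give $1/2\le J(u')/J(u)\le2$ and $|J'(u)|\le J(u)/u$. With $\theta=q_a$, we thus have $\theta/4\le q_l\le4\theta$ on $B$.

Suppose first that $\theta\notin[1/64,64]$, and let $\bar\xi$ be the mean over $B$. The sum in $S_B$ is at most $s\big(\log(4\theta)-\theta\bar\xi/4+\bar\xi\big)$. This is negative if $\bar\xi\in[1/2,2]$. Otherwise, maximizing over $\theta$ bounds it by $s\big(\rho(\bar\xi)+\log16\big)\le16s\rho(\bar\xi)$. In both cases \eqref{eq:chernoff} applies.

Now let $\theta\in[1/64,64]$, and let $\W$ be the set of the resulting vectors $w=(q_l-1)_{l\in B}$. Since $q_l\le256$, the sum in $S_B$ is at most
$$
G(w)-2\lambda_0\|w\|^2,\qquad G(w)=\sum_{l\in B}(1-\xi_l)w_l,\quad\lambda_0=2^{-18}.
$$
The functions $x\mapsto J(ax/n)/J_0(a/n)$, $1\le x\le\min\{2,n/(2a)\}$, are concave, with values and slopes bounded by $128$. Such a class has entropy at most $C\eps^{-1/2}$ in the supremum norm \citep{Br76}. Hence, for $\eps_i=2^{-i}s^{-2/5}$, there are $\eps_i$-nets $\W_i\subseteq\W$ in that norm with $\log|\W_i|\le C2^{i/2}s^{1/5}$. Let $w^i$ be a point of $\W_i$ nearest to $w$.

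We have $\E_Qe^{\lambda G(w)}\le e^{\lambda^2\|w\|^2}$ whenever $\|\lambda w\|_\infty\le1/2$. Use this with $\lambda=\lambda_0$ for the points $w^0$, and with $\lambda=2^{3i/4}/6$ for the increments $w^i-w^{i-1}$, whose entries are at most $3\eps_i$ in absolute value. By union bounds, outside an event of probability $\sum_{i\ge0}e^{-t-i}\le2e^{-t}$, all $w\in\W$ satisfy
\begin{align*}
G(w^0)-\lambda_0\|w^0\|^2&\le C(s^{1/5}+t),\\
G(w^i-w^{i-1})&\le C\big(2^{-i/4}s^{1/5}+2^{-3i/4}(t+i)\big)\qquad(i\ge1).
\end{align*}
Summing these bounds and using $2\|w\|^2\ge\|w^0\|^2-2s^{1/5}$ proves \eqref{eq:block}.

\emph{The case of $m$ affine pieces.} Now $J_0$ is affine on each of at most $m$ intervals, and $\hJ/J_0$ is quasi-concave on each of them. The indices thus split into at most $2m$ runs on which $r_l$ is monotone. There are at most $n^m$ possibilities for the turning points.

Fix a run of length $s$ and a direction. Let $S'$ be the supremum of $\sum_l\big(\log q_l-\xi_l(q_l-1)\big)$ over positive sequences $q$ on the run that are monotone in this direction. It is attained when $1/q_l$ is the slope of the concave majorant, or of the convex minorant, of the partial sums of the $\xi_l$ \citep[Section~1.5]{RWD88}. Consequently, $S'=\sum_is_i\rho(\bar\xi_i)$, where $s_i$ and $\bar\xi_i$ are the lengths and slopes of the faces. Up to their order, the lengths are distributed as the cycle lengths of a uniform random permutation of $s$ elements, and the slopes as independent means of that many exponential variables \citep{AP11}. By \eqref{eq:chernoff},
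$$
\E_Qe^{S'/2}\le\E\,3^{\text{number of cycles}}=(s+1)(s+2)/2\le n^2.
$$
Disjoint runs are independent. Summing over the turning points gives $\E_Qe^{S/2}\le n^{5m}$.
\end{proof}

Theorem~\ref{thm:moment}, Markov's inequality and Proposition~\ref{prop:Delta} together give our main result.

\begin{theorem}[Self-regularization]\label{thm:main}
There is a universal constant $C$ such that, for every log-concave density $f_0$, every $n\ge2$ and every $t\ge0$,
$$
P\big(K>C(n^{1/5}+t)\big)\le e^{-t}.
$$
If $\log f_0$ consists of at most $m$ affine pieces on its support, then also
$$
P\big(K>C(m\log(en)+t)\big)\le e^{-t}.
$$
In particular, $\E K=O(n^{1/5})$ and $\E K=O(m\log n)$, respectively, with universal constants.
\end{theorem}

\subsection{A Matching Lower Bound}

The exponent $1/5$ cannot be improved. As in the lower bound of \citet{PW20} for mixtures, the reason is that an accurate estimator needs many pieces.

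\begin{theorem}\label{thm:lower}
Suppose that $\log f_0$ is twice continuously differentiable, with negative second derivative, on some open interval. Then there is $c_0>0$, depending on $f_0$ only, such that for all $n\ge2$,
$$
P\big(c_0n^{1/5}\le K\le Cn^{1/5}\big)\ge1-2\exp(-n^{1/5}).
$$
\end{theorem}

\begin{proof}
We have $J_0''=\big((\log f_0)''/f_0\big)\circ F_0^{-1}$ on the corresponding interval of quantiles, where $F_0$ is the true distribution function. So $J_0''\le-\gamma<0$ on some compact interval in $(0,1)$. Divide it into $2K$ intervals of equal length $\omega$. On at least $K$ of them $\hJ$ is affine. On such an interval, $g=J_0-\hJ$ satisfies
$$
g(u)-2g(u+\omega/3)+g(u+2\omega/3)\le-\gamma\omega^2/9
$$
for all $u$ in the first third. Hence $|g|\ge\gamma\omega^2/36$ on a subset of measure at least $\omega/3$. Since $\rho(y)\ge c\min\{1,(g/J_0)^2\}$ and $J_0$ is bounded, \eqref{eq:Delta} gives $\Delta\ge c_1nK^{-4}$, where $c_1>0$ depends on $f_0$ only. Now apply Proposition~\ref{prop:Delta} and Theorem~\ref{thm:main} with $t=n^{1/5}$.
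\end{proof}

\begin{example}
For normal, logistic and Gumbel samples, $K$ is of exact order $n^{1/5}$ with probability tending to one. For uniform and exponential samples ($m=1$), and for Laplace samples ($m=2$), it is at most of order $\log n$.
\end{example}

\subsection{The Knots of the Invelope}

Let $W$ be a two-sided Brownian motion and $Y(t)=\int_0^tW(s)\,ds-t^4$. Up to a change of sign, \citet{GJW01} construct an almost surely unique process $H\le Y$, the \emph{invelope}, such that $H''$ is concave and $\int_{-\infty}^\infty(Y-H)\,dH'''=0$. Its knots are the points at which $H''$ is not locally affine.

We use the following result of \citet[Section~4]{BRW09}. If $\psi_0=\log f_0$ is twice continuously differentiable near $x$ and $\psi_0''(x)<0$, then
\begin{equation}\label{eq:local}
t\mapsto n^{2/5}\big(\log\hat f(x+tn^{-1/5})-\psi_0(x)-\psi_0'(x)\,tn^{-1/5}\big)
\end{equation}
converges in distribution, uniformly on compact sets, to $t\mapsto\alpha_xH''(\beta_xt)$. The constants $\alpha_x,\beta_x>0$ are continuous functions of $f_0(x)$ and $\psi_0''(x)$.

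\begin{corollary}
For every $M>0$, the expected number of knots of $H$ in $(-M,M)$ is at most $CM$. In particular, almost surely the knots are isolated and $H$ is a cubic spline.
\end{corollary}

\begin{proof}
For a concave function $g$, let $\nu_M(g)\le\infty$ be the number of points of $(-M,M)$ in the support of the measure $g''$. Locally uniform convergence of concave functions implies vague convergence of these measures, so $\nu_M$ is lower semicontinuous. Take $f_0$ to be standard normal and put $\beta=\min_{0\le x\le1}\beta_x>0$. Let $K_x$ be the number of knots of $\hat f$ within distance $Mn^{-1/5}$ of $x$. The convergence of \eqref{eq:local} and the portmanteau theorem give $\E\nu_{\beta M}(H'')\le\liminf_n\E K_x$ for each $x\in[0,1]$. Integrating over $x$, we obtain from Fatou's lemma and Theorem~\ref{thm:main} that
$$
\E\nu_{\beta M}(H'')\le\liminf_n\,2Mn^{-1/5}\,\E(K+1)\le CM.
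$$
Replacing $M$ by $M/\beta$ proves the claim.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

The log-concave MLE selects at most a constant multiple of $n^{1/5}$ pieces, with exponential tails and uniformly over all log-concave densities. This is the exact order as soon as the true log-density is smooth and strictly curved somewhere, and the estimator selects far fewer pieces if the true log-density has few. The upper bounds come from one inequality between the number of pieces and the likelihood ratio, which in turn rests on the linear way in which the spacings enter the optimality conditions.

Our results concern one dimension and a correctly specified model, and the proofs use both restrictions. We have not shown that the bound $m\log n$ is sharp, nor have we identified a limit for $n^{-1/5}K$.

\end{document}
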